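\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathscr O}
\newcommand{\cG}{\mathscr G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Prism}{\boldsymbol{\Delta}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
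\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\title{Characteristic classes and vanishing theorem\\ for congruence subgroups of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the integral characteristic classes of a flat bundle with complex structure group over a finite complex vanish as soon as the holonomy is congruent to $1$ modulo an element of $p$-adic valuation greater than $1/(p-1)$, for a single prime $p$. The bound is sharp, and is independent of the group and of the degree. In particular, all Chern classes of the principal congruence subgroup of level $n$ in $\SL_N(\bZ)$ are zero for $n\ge 3$, and $c_2,\dotsc,c_N$ have order exactly $2$ for $n=2$. The proof compares two estimates in the prismatic cohomology of classifying schemes.
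\end{abstract}

\section{Introduction}
Grothendieck showed in \cite{Gr} that the Chern classes
\[ c_i(\rho)\in H^{2i}(\Gamma,\bZ) \]
of a representation $\rho$ of a discrete group $\Gamma$ are controlled by the arithmetic of a field of definition of $\rho$. The basic example is the standard representation of $\SL_N(\bZ)$. Its Chern classes are torsion, and for $N$ large and $p$ an odd prime, the $p$-part of the order of $c_i$ is $p^{1+\ord_p(i)}$ when $p-1$ divides $i$, and is $1$ otherwise (see Arlettaz \cite{Ar1} and Eckmann-Mislin \cite{EM}). One would like to know which congruence conditions kill this torsion.

Deligne and Sullivan \cite{DS} gave a sufficient condition involving two primes. Let $X$ be a finite complex, let $R\subset\bC$ be a finitely generated ring, and let $\rho:\pi_1(X)\to\GL_N(R)$ be trivial modulo two maximal ideals of \emph{different} residue characteristics. Then the associated complex vector bundle is trivial. In their proof a congruence in characteristic $p$ takes care of all primes except $p$, and the second ideal is there to deal with $p$. For the principal congruence subgroups
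\[ \Gamma_N(n):=\Ker\big(\SL_N(\bZ)\to\SL_N(\bZ/n)\big) \]
this leaves open the following problem.
\begin{quote}
\emph{What are the orders of the Chern classes of $\Gamma_N(n)$ when $n$ is a power of a prime $p$? More generally, what does a congruence at $p$ imply for the $p$-primary characteristic classes of a flat bundle?}
\end{quote}

The cohomology and the characteristic classes of $\Gamma_N(n)$ were studied in low degrees by Arlettaz \cite{Ar2}. Calegari \cite{Ca} and Randal-Williams \cite{RW} investigated the stable $\bF_p$-cohomology at $p$-power level. The formula of \cite{RW} holds in degrees less than $p-1$, whereas the first class in question, $c_{p-1}$, has degree $2p-2$. Lazard's theory \cite{La} shows that restriction from level $p^a>2$ to level $p^{a+1}$ in $\GL_N(\bZ_p)$ kills continuous $\bF_p$-cohomology of positive degree, but it does not cover the first step, from level $1$ to level $p$. We know of no earlier solution of the problem. In this paper we determine the orders for all $N$, all $n\ge2$ and all degrees, by proving a sharp vanishing theorem for arbitrary smooth affine group schemes.

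\subsection{Setting and results}\label{sect1.1}
Fix a prime $p$ and a valuation $v:\bC\to\bR\cup\{\infty\}$ with $v(p)=1$. Let $\cO_v$ be its valuation ring, and let $G$ be a smooth affine group scheme over $\cO_v$. We do \emph{not} require $G$ to be reductive or connected. For a non-zero $\lambda\in\cO_v$, put
\[ G(\cO_v,\lambda):=\Ker\big(G(\cO_v)\to G(\cO_v/\lambda)\big)\subset G(\bC). \]
Let $BG(\bC)$ be the classifying space of the Lie group $G(\bC)$. For a connected CW complex $X$, a homomorphism $\rho:\pi_1(X)\to G(\bC)$ defines a flat principal bundle on $X$. We write $\alpha(\rho)\in H^j(X,\Lambda)$ for its characteristic class attached to $\alpha\in H^j(BG(\bC),\Lambda)$.

\begin{thm}[\S\ref{sect6}]\label{thm1}
Let $\rho:\pi_1(X)\to G(\cO_v,\lambda)$ be a homomorphism, and let $\alpha\in H^j(BG(\bC),\Lambda)$, where $j\ge1$ and $\Lambda$ is $\bZ$ or $\bZ/n$. If $\Lambda=\bZ$, assume that $H_{j-1}(X,\bZ)$ modulo torsion is finitely generated.
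\begin{enumerate}
\item[\rm(1)] If $v(\lambda)>1/(p-1)$, then $\alpha(\rho)=0$.
\item[\rm(2)] If $v(\lambda)=1/(p-1)$, then $p\cdot\alpha(\rho)=0$. If moreover $j$ is odd, then $\alpha(\rho)=0$.
\end{enumerate}
\end{thm}

The bound in (1) cannot be improved in any even degree. Indeed, if $v(\lambda)\le1/(p-1)$, then $\GL_1(\cO_v,\lambda)$ contains the group of $p$-th roots of unity, on which all powers of $c_1$ are non-zero. Thus the congruence which excludes torsion elements in Minkowski's lemma is exactly the one which kills all characteristic classes. In the language of ideals, Theorem \ref{thm1} gives the following.

\begin{cor}[\S\ref{sect6}]\label{cor1}
Let $R\subset\bC$ be a regular local ring with maximal ideal $\fm$ and residue characteristic $p$, and let $e$ be the largest integer with $p\in\fm^e$. Let $G$ be a smooth affine group scheme over $R$, and let $X$ be a finite connected complex. If $\rho:\pi_1(X)\to G(R)$ is trivial modulo $\fm^a$ with $a(p-1)>e$, then $\alpha(\rho)=0$ for all $\alpha\in H^j(BG(\bC),\Lambda)$ with $j\ge1$ and $\Lambda=\bZ$ or $\bZ/n$.
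\end{cor}

For instance, if $R$ is unramified and $p$ is odd, then triviality modulo $\fm$ is enough. So the second prime of Deligne-Sullivan is not needed as far as characteristic classes are concerned. We do not prove that the bundle itself is trivial under this hypothesis.

The proof rests on two estimates in the prismatic cohomology \cite{BS} of the classifying scheme of $G$. First, an \'etale class of degree $j$ is a prismatic class with a denominator of valuation at most $\lfloor j/2\rfloor/(p-1)$, up to an arbitrarily small error. Second, the values of a prismatic class of degree $j$ on the homology of $G(\cO_v,\lambda)$ are divisible by an element of valuation $\lceil j/2\rceil\,v(\lambda)$. For the latter we deform $G$ to the normal bundle of its unit section. Prismatic cohomology is not homotopy invariant, so the special fiber, a vector group, has a large cohomology. However, its weights grow with the degree, and this forces the divisibility. The prismatic cohomology of classifying stacks and prismatic characteristic classes were studied earlier by Kubrak-Prikhodko \cite{KP}, in connection with a conjecture arising from Totaro's work \cite{To}.

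\subsection{Arithmetic groups}
For $2\le N\le\infty$, let $c_i(\Gamma_N(n))\in H^{2i}(\Gamma_N(n),\bZ)$ be the $i$-th Chern class of the standard representation, where $\Gamma_\infty(n):=\bigcup_N\Gamma_N(n)$. It is zero for $i=1$ and for $i>N$. The remaining classes are as follows.

\begin{thm}[\S\ref{sect7}]\label{thm2}
Let $i$ be an integer with $2\le i\le N$.
\begin{enumerate}
\item[\rm(1)] We have $c_i(\Gamma_N(n))=0$ for every $n\ge3$.
\item[\rm(2)] The class $c_i(\Gamma_N(2))$ has order exactly $2$.
\end{enumerate}
\end{thm}

\medskip
We collect the facts on prismatic cohomology that we use in \S\ref{sect2}. The bound on denominators is proved in \S\ref{sect3}. The deformation is studied in \S\ref{sect4} and yields the divisibility theorem in \S\ref{sect5}. We combine the two estimates in \S\ref{sect6}. The last section contains the proof of Theorem \ref{thm2}, and applications to moduli of abelian varieties and to hyperbolic manifolds.

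\subsection{Notation and conventions}\label{notation}
We fix a complete algebraically closed valued field $(C,v)$ extending $(\bC,v)$ whose residue field $k$ is not algebraic over $\bF_p$. For example, one can take a completed algebraic closure of $\bC(T)$ with the Gauss valuation. Let $\cO$ be its valuation ring and let $\cO^\flat$ be the tilt of $\cO$, with the multiplicative surjection $x\mapsto x^\sharp$ onto $\cO$ and the valuation $v(x):=v(x^\sharp)$. Put
\[ A:=W(\cO^\flat). \]
This is a local ring with residue field $k$, and its Frobenius $\phi$ is bijective. We fix a generator $d$ of the kernel of the surjection $A\to\cO$, $[x]\mapsto x^\sharp$. For $a\in A$ we write $v(a)$ for the valuation of $a\bmod p\in\cO^\flat$. Then
\begin{equation}\label{eq-val}
 v(ab)=v(a)+v(b),\qquad v(\phi^{-1}(a))=v(a)/p,\qquad v(d)=1 .
\end{equation}
For a non-zero $x\in\cO^\flat$, the element $[x]$ is a non-zero-divisor in $A/p$ and in $A/d$. Hence $p$ and $d$ are non-zero-divisors in $A/[x]$.

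For an object $K$ of a derived category, $K/f$ is the cone of the multiplication by $f$. Quotients of rings are taken in the ordinary sense. For a group or a group scheme $H$, we write $H^\bullet$ for its nerve $[n]\mapsto H^n$. Groups of points are regarded as discrete groups when we take their homology or cohomology.

In \S\S\ref{sect2}--\ref{sect5} we fix an integer $m\ge1$, and $G$ denotes a smooth affine group scheme over $\cO$.

\section{Prismatic cohomology of classifying schemes}\label{sect2}
By a \emph{prism} we mean a bounded prism $(B,(d))$ over $(A,(d))$ in the sense of \cite{BS}. For a smooth affine scheme $U$ over $B/d$, let $\Prism(U/B)$ be the prismatic cohomology of the $p$-adic completion $\widehat U$. It is an object of the derived $\infty$-category of $B$, lies in degrees $\ge0$, and is functorial in $B$ and $U$. For $U=\Spec(B/d)$ it equals $B$. We use four of its properties, cf.\ \cite{BS} Theorems 1.8 and 15.3.
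\begin{enumerate}
\item[(P1)] (\emph{Hodge-Tate comparison}) There are natural isomorphisms $H^b(\Prism(U/B)/d)\cong\Omega^b(\widehat U)$. Here differential forms are relative to $B/d$, and the twists are trivialized by $d$.
\item[(P2)] (\emph{Base change}) For a map of prisms $B\to B'$, the $(p,d)$-completion of $\Prism(U/B)\otimes^L_BB'$ is $\Prism(U_{B'/d}/B')$.
\item[(P3)] (\emph{Nygaard filtration}) Let $B=A$ and $\Prism:=\Prism(U/A)$. The linearized Frobenius $\phi^*\Prism\to\Prism$ becomes an isomorphism after inverting $d$. It underlies a natural map of filtered objects $\mathcal N^i\to(d^i)\otimes_A\Prism$ $(i\ge0)$ with $\mathcal N^0=\phi^*\Prism$. On the $i$-th graded pieces this map is the canonical map $\tau^{\le i}(\Prism/d)\to\Prism/d$, and $\mathcal N^i\to(d^i)\otimes_A\Prism$ is an isomorphism for large $i$, depending on $U$.
\item[(P4)] (\emph{\'Etale comparison}) For $B=A$ there is a natural map
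\[ R\Gamma_\et(U_C,\bZ/p^m)\lra\big((\Prism(U/A)/p^m)[1/d]\big)^{\phi=1}, \]
which is given by the inclusion $\bZ/p^m\subset(A/p^m)[1/d]$ when $U=\Spec(\cO)$.
\end{enumerate}
The last assertion of (P3) holds because Frobenius identifies $\mathcal N^\bullet$ with the natural filtration of $L\eta_d\Prism$, cf.\ \cite{BMS} Proposition 5.8. The map in (P4) is the restriction to the rigid generic fiber of $\widehat U$, followed by the comparison isomorphism.

\begin{defn}
A \emph{pair} $(B,H)$ consists of a prism $B$ and a smooth affine group scheme $H$ over $B/d$. A \emph{morphism} $(B,H)\to(B',H')$ consists of a map of prisms $B\to B'$ over $A$ and a homomorphism $H'\to H_{B'/d}$. For $r\ge1$ we put
\begin{align*}
 M^j(H/B)&:=H^j\big(\Tot\Prism(H^\bullet/B)/p^m\big),\\
 M^j_r(H/B)&:=H^j\big((\Tot\Prism(H^\bullet/B)/p^m)/d^r\big),\\
 \mathcal H^{a,b}(H)&:=H^a\big(\Omega^b(H^\bullet)\otimes\bZ/p^m\big).
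\end{align*}
These $B$-modules are covariant in the pair.
\end{defn}

Put $\Gamma:=H(B/d)$. Every element of $\Gamma^n$ is a section of $H^n$. Pulling back along these sections gives a map from $\Tot\Prism(H^\bullet/B)$ to the cochain complex $C^*(\Gamma,B)$. We obtain pairings
\begin{align*}
 \pair{\ }{\ }&:M^j(H/B)\times H_j(\Gamma,\bZ/p^m)\lra B/p^m,\\
 \pair{\ }{\ }&:M^j_r(H/B)\times H_j(\Gamma,\bZ/p^m)\lra B/(p^m,d^r),
\end{align*}
which are $B$-linear in the first variable. They are compatible with each other, with homomorphisms of group schemes over $B/d$, and with base change along maps of prisms.

In the same way a class $\alpha\in H^j_\et(G_C^\bullet,\bZ/n)$ restricts to $H^j(G(\cO),\bZ/n)$. We write $\pair{\alpha}{z}\in\bZ/n$ for its value on $z\in H_j(G(\cO),\bZ/n)$.

\begin{lem}\label{lem-dev}
Assume that $B/d$ is $p$-torsion free. Then $M^j_r(H/B)$ has a finite filtration whose graded pieces are subquotients of the modules $\mathcal H^{a,b}(H)$ with $a+b=j$. This description is compatible with automorphisms of the pair.
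\end{lem}
\begin{proof}
The filtration by powers of $d$ reduces us to $r=1$. Since $\Omega^b(\widehat{H^n})$ is $p$-torsion free, (P1) shows that the $b$-th cohomology of $(\Prism(H^n/B)/p^m)/d$ is $\Omega^b(H^n)\otimes\bZ/p^m$. So there is a first quadrant spectral sequence $E_2^{a,b}=\mathcal H^{a,b}(H)\Rightarrow M_1^{a+b}(H/B)$.
\end{proof}

\section{Denominators of \'etale classes}\label{sect3}
This section contains the first of the two estimates.

\begin{thm}\label{thm-den}
Let $\alpha\in H^j_\et(G_C^\bullet,\bZ/p^m)$, and put $h:=\lfloor j/2\rfloor$. For every $\epsilon>0$ there exist $a\in A$ and $y\in M^j(G/A)$ such that $v(a)<h/(p-1)+\epsilon$ and
\[ \pair yz=a\cdot\pair\alpha z\quad\text{in }\ A/p^m \]
for all $z\in H_j(G(\cO),\bZ/p^m)$.
\end{thm}

Two lemmas precede the proof. The first is the algebraic form of a theorem of Bott \cite{Bott}, cf.\ \cite{To}. We recall the argument because our base is not a field.

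\begin{lem}\label{lem-bott}
We have $\mathcal H^{a,b}(G)=0$ for $a<b$.
\end{lem}
\begin{proof}
We work over $\cO/p^m$ throughout. Let $\omega$ be the finite free module of left invariant $1$-forms on $G$. The nerve $G^\bullet$ is the quotient of the simplicial scheme $E_n:=G^{n+1}$ by the diagonal right action of $G$, and each $E_n\to G^n$ is a trivial torsor. Let $L^q$ be the kernel of the augmentation of the free abelian group on $\{0,\dotsc,q\}$. Then $L^\bullet$ is a cosimplicial group whose normalized complex is $\bZ$ placed in degree $1$. The pull-back of $\Omega^1(G^n)$ to $E_n$ is $\cO(E_n)\otimes\omega\otimes L^n$. Therefore $\Omega^b(G^\bullet)$ is the diagonal of the bicosimplicial module
\[ D^{n,q}:=\big(\cO(E_n)\otimes{\textstyle\bigwedge^b}(\omega\otimes L^q)\big)^G . \]
For fixed $n$ we have $D^{n,\bullet}\cong\cO(G^n)\otimes\bigwedge^b(\omega\otimes L^\bullet)$.

The simplicial module dual to $\bigwedge^b(\omega\otimes L^\bullet)$ computes the $b$-th derived exterior power of $\omega^\vee[1]$. By the d\'ecalage isomorphism (\cite{Il} Chapter I, 4.3.2.1), its only homotopy group is the $b$-th divided power of $\omega^\vee$, in degree $b$. All these modules are free, so $D^{n,\bullet}$ has cohomology only in degree $b$. The lemma now follows from the Eilenberg-Zilber theorem.
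\end{proof}

\begin{lem}\label{lem-height}
Put $M:=M^j(G/A)$ and $h:=\lfloor j/2\rfloor$.
\begin{enumerate}
\item[\rm(1)] The Frobenius $\phi$ of $M$ extends to a bijection of $M[1/d]$.
\item[\rm(2)] We have $d^hM\subset\phi(M)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The elements $d$, $\phi(d)$ and $\phi^{-1}(d)$ generate ideals with the same radical in $A/p^m$. Inverting $d$ commutes with $\Tot$ for complexes which are uniformly bounded below. So the assertion follows from (P3) and the bijectivity of $\phi$ on $A$.

(2) Put $\Prism^n:=\Prism(G^n/A)$, and let $Q_i^n$ be the cone of the map
\[ \mathcal N^i/p^m\lra\big((d^i)\otimes_A\Prism^n\big)/p^m \]
given by (P3). There are distinguished triangles, natural in $[n]$,
\[ Q^n_{i+1}\lra Q^n_i\lra T^n_i:=\big(\tau^{>i}(\Prism^n/d)\big)/p^m\lra Q^n_{i+1}[1]. \]
By (P1), $H^b(T^n_i)$ is $\Omega^b(G^n)\otimes\bZ/p^m$ for $b>i$ and is zero for $b\le i$. For fixed $n$ we have $Q_i^n=0$ for large $i$. Hence $Q^n_i$ lies in degrees $>i$ for all $n$ and $i$, and so $H^j(\Tot Q_j^\bullet)=0$.

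On the other hand, $\Tot T^\bullet_i$ lies in degrees $\ge2i+2$ by Lemma \ref{lem-bott}. Thus $H^j(\Tot T_i^\bullet)=0$ for all $i\ge h$. Descending induction on $i$ gives $H^j(\Tot Q^\bullet_h)=0$. Consequently the first arrow in
\[ H^j(\Tot\mathcal N^h/p^m)\lra(d^h)\otimes_AM\lra M \]
is surjective, and the composite has image $d^hM$. The composite also factors through the linearized Frobenius $\phi^*M\to M$, whose image is $\phi(M)$ because $\phi$ is bijective on $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-den}]
We use the standard estimate for Frobenius modules of finite height, which goes back to Fontaine \cite{Fo}. Put $M:=M^j(G/A)$. By (P4), $\alpha$ defines an element $\widetilde\alpha\in M[1/d]$ with $\phi(\widetilde\alpha)=\widetilde\alpha$. Naturality of (P4) with respect to the $\cO$-points of the schemes $G^n$ gives
\begin{equation}\label{eq-comp}
 \pair{\widetilde\alpha}z=\pair\alpha z\quad\text{in }\ (A/p^m)[1/d].
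\end{equation}
Let $\overline M$ be the image of $M$ in $M[1/d]$, and put
\[ J:=\{a\in A\mid a\widetilde\alpha\in\overline M\},\qquad\nu:=\inf\{v(a)\mid a\in J\}. \]
As $J$ contains a power of $d$, the number $\nu$ is finite.

Let $a\in J$. By Lemma \ref{lem-height}\,(2) there is an $x\in\overline M$ with
\[ \phi(x)=d^ha\,\widetilde\alpha=\phi\big(\phi^{-1}(d^ha)\,\widetilde\alpha\big). \]
Hence $\phi^{-1}(d^ha)\in J$ by Lemma \ref{lem-height}\,(1). By \eqref{eq-val} we get $\nu\le(h+\nu)/p$, that is, $\nu\le h/(p-1)$.

Now choose $a\in J$ with $v(a)<h/(p-1)+\epsilon$, and a lift $y\in M$ of $a\widetilde\alpha$. Since $A/p^m$ has no $d$-torsion, the required equality follows from \eqref{eq-comp}.
\end{proof}

\section{Deformation to the Lie algebra}\label{sect4}
Write $G=\Spec(P)$, and let $I\subset P$ be the ideal of the unit section. We consider the affine deformation to the normal bundle of this section (cf.\ \cite{Fu} Chapter 5), which is also known as a dilatation or N\'eron blow-up (cf.\ \cite{WW}):
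\[ \cG:=\Spec\big(P[t,t^{-1}I]\big),\qquad P[t,t^{-1}I]\subset P[t,t^{-1}]. \]
For $\lambda\in\cO$ we write $\cG_\lambda$ for its fiber at $t=\lambda$. The next lemma is standard.

\begin{lem}\label{lem-def}
$\cG$ is a smooth affine group scheme over $\cO[t]$, and $\cG\to G_{\cO[t]}$ is a homomorphism. Moreover:
\begin{enumerate}
\item[\rm(1)] $\cG_0$ is the vector group $V:=\Spec(\Sym(I/I^2))$.
\item[\rm(2)] For $\lambda\ne0$, the map $\cG_\lambda(\cO)\to G(\cO)$ is an isomorphism onto $G(\cO,\lambda):=\Ker(G(\cO)\to G(\cO/\lambda))$.
\end{enumerate}
\end{lem}
\begin{proof}
Over the complement of the unit section, $\cG$ is obtained from $G_{\cO[t]}$ by inverting $t$. A neighborhood of the unit section admits an \'etale map to $\bA^N$ for which the unit section is the inverse image of the origin. Over this neighborhood, $\cG$ is the pull-back of the endomorphism $(x,t)\mapsto(tx,t)$ of $\bA^N\times\bA^1$. So $\cG$ is smooth over $\cO[t]$, and $\cG_0=V$ as schemes.

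The comultiplication sends $x\in I$ to $x\otimes1+1\otimes x$ modulo $I\otimes I$, and the antipode preserves $I$. Hence both extend to $P[t,t^{-1}I]$, and $t^{-1}x$ is primitive modulo $t$. This gives the group structure and (1).

Finally, let $\lambda\neq 0$. A homomorphism of $\cO$-algebras $g:P\to\cO$ extends uniquely to $P[t,t^{-1}I]\to C$ with $t\mapsto\lambda$. The extension has values in $\cO$ if and only if $g(I)\subset\lambda\cO$. This is (2).
\end{proof}

Let $B$ be the $(p,d)$-adic completion of $A[t]$, with $\phi(t)=t^p$. It is a prism, and $B/d$ is the $p$-adic completion of $\cO[t]$. We keep the notation $\cG$ for the base change of $\cG$ to $B/d$. There are morphisms of pairs
\begin{equation}\label{eq-pairs}
 (A,G)\lra(B,\cG)\lra(A,V),
\end{equation}
the second of which is given by $t\mapsto0$.

\begin{prop}\label{prop-div}
For all $r\ge1$ and $j\ge 0$, the image of $M^j_r(G/A)\to M^j_r(\cG/B)$ is contained in $t^{\lceil j/2\rceil}M^j_r(\cG/B)$.
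\end{prop}

The proof uses the scaling symmetry of $\cG$. Choose a unit $u\in\cO^\flat$ whose residue class is transcendental over $\bF_p$. Let $\sigma$ be the $A$-linear automorphism of the prism $B$ with $\sigma(t)=[u]^{-1}t$. Together with the $P$-linear automorphism $t\mapsto(u^\sharp)^{-1}t$ of $P[t,t^{-1}I]$, it defines an automorphism $\sigma$ of the pair $(B,\cG)$. The morphisms \eqref{eq-pairs} are equivariant, where $\sigma$ acts trivially on $(A,G)$ and multiplies the linear coordinates of $V$ by $u^\sharp$.

\begin{defn}
An $A[\sigma]$-module $E$ is \emph{weighted} if each of its elements is killed by a finite product of operators $\sigma-[u]^w$ with $w\in\bZ$, repetitions being allowed. We write $E_w$ for the submodule of elements killed by a power of $\sigma-[u]^w$.
\end{defn}

Weighted modules are closed under submodules, quotients and extensions. For $w\ne w'$ the element $[u]^w-[u]^{w'}$ is a unit of $A$, since its image in $k$ is non-zero. By the Chinese remainder theorem, a weighted module $E$ is therefore the direct sum of the $E_w$, and $E\mapsto E_w$ is an exact functor on weighted modules.

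\begin{lem}\label{lem-wt}
\begin{enumerate}
\item[\rm(1)] The modules $M^j_r(\cG/B)$ and $M^j_r(V/A)$ are weighted.
\item[\rm(2)] We have $M^j_r(V/A)_w=0$ for $2w<j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Grade $P[t,t^{-1}I]$ by placing $P$ in degree $0$ and $t$ in degree $-1$. Then $\Omega^b(\cG^\bullet)\otimes\bZ/p^m$ and $\Omega^b(V^\bullet)\otimes\bZ/p^m$ are cosimplicial $\bZ$-graded modules, and $\sigma$ acts by $[u]^w$ in degree $w$. So $\mathcal H^{a,b}(\cG)$ and $\mathcal H^{a,b}(V)$ are weighted, and Lemma \ref{lem-dev} applies.

(2) By Lemma \ref{lem-dev} it suffices to show that $\mathcal H^{a,b}(V)_w=0$ for $w<\max(a,b)$. We compute with normalized cochains. The module $\Omega^b(V^a)\otimes\bZ/p^m$ has a basis of monomials in the linear coordinates of $V^a$ and their differentials, and each coordinate or differential has weight $1$. Every such monomial contains $b$ differentials, so its weight is at least $b$. A cochain is normalized if it restricts to zero along each of the $a$ embeddings $V^{a-1}\to V^a$ which insert $0$. Hence the normalized cochains are spanned by the monomials which involve all $a$ factors of $V^a$. These have weight at least $a$.
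\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-div}]
Put $E:=M^j_r(\cG/B)$. The element $t$ is a non-zero-divisor of $B$, and $B/t=A$. Hence (P2) gives an exact sequence
\[ E\overset{t}{\lra}E\lra M^j_r(V/A). \]
The second arrow commutes with $\sigma$. The first arrow sends $E_{w+1}$ to $E_w$, because
\[ (\sigma-[u]^w)(ty)=[u]^{-1}t\cdot(\sigma-[u]^{w+1})(y)\qquad(y\in E). \]
By Lemma \ref{lem-wt} we obtain $E_w=tE_{w+1}$ whenever $2w<j$. Applying this to $w=0,1,\dotsc,\lceil j/2\rceil-1$, we get $E_0\subset t^{\lceil j/2\rceil}E$. The image of $M^j_r(G/A)$ is fixed by $\sigma$, so it lies in $E_0$.
\end{proof}

\section{Divisibility theorem}\label{sect5}
Let $\lambda\in\cO$ satisfy $0<v(\lambda)<\infty$, and choose $\lambda^\flat\in\cO^\flat$ with $(\lambda^\flat)^\sharp=\lambda$. We obtain the second estimate by specializing $t$ to $[\lambda^\flat]$.

\begin{thm}\label{thm-div}
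Let $j\ge1$ and put $s:=\lceil j/2\rceil$. Let $y\in M^j(G/A)$ and $z\in H_j(G(\cO,\lambda),\bZ/p^m)$.
\begin{enumerate}
\item[\rm(1)] $\pair yz$ is divisible by $[\lambda^\flat]^s$ in $A/p^m$.
\item[\rm(2)] If $v(\lambda)\le1$, then $\pair y{pz}$ is divisible by $[\lambda^\flat]^{s+1}$ in $A/p^m$.
\end{enumerate}
\end{thm}
\begin{proof}
A power of $d$ lies in the ideal $(p,[\lambda^\flat]^{s+1})$, so we can fix $r$ with $d^r\in(p^m,[\lambda^\flat]^{s+1})$. It is then enough to prove both divisibilities in $A/(p^m,d^r)$.

(1) By Proposition \ref{prop-div}, the image of $y$ in $M^j_r(\cG/B)$ is of the form $t^sy'$. The $A$-algebra map $B\to A$ with $t\mapsto[\lambda^\flat]$ commutes with Frobenius, so it gives a morphism of pairs $(B,\cG)\to(A,\cG_\lambda)$. Its composite with $(A,G)\to(B,\cG)$ is the morphism defined by the homomorphism $\cG_\lambda\to G$. Let $y'_\lambda\in M^j_r(\cG_\lambda/A)$ be the image of $y'$. By Lemma \ref{lem-def}\,(2) we may regard $z$ as a homology class of $\cG_\lambda(\cO)$, and we obtain
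\begin{equation}\label{eq-spec}
 \pair yz=[\lambda^\flat]^s\cdot\pair{y'_\lambda}z\quad\text{in }\ A/(p^m,d^r).
\end{equation}

(2) Put $A':=A/[\lambda^\flat]$. This ring is $p$-torsion free and inherits a Frobenius lift from $A$. It is derived $(p,d)$-complete, and $d$ is a non-zero-divisor in it, cf.\ \S\ref{notation}. The ring $A'/d=\cO/\lambda$ is killed by $p$. Thus $A'$ is a prism. The base change of $\cG_\lambda$ to $\cO/\lambda$ equals that of $\cG_0=V$. Consequently the image of $\pair{y'_\lambda}{z}$ in $A'/(p^m,d^r)$ depends only on the image of $z$ in
\[ H_j(V(\cO/\lambda),\bZ/p^m). \]
The group $V(\cO/\lambda)$ is an $\bF_p$-vector space. By the K\"unneth formula and a passage to the limit, its integral homology is killed by $p$ in positive degrees. The same holds with coefficients in $\bZ/p^m$, because the universal coefficient sequence splits. Hence $\pair{y'_\lambda}{pz}$ is divisible by $[\lambda^\flat]$, and (2) follows from \eqref{eq-spec}.
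\end{proof}

\section{Vanishing theorem}\label{sect6}
We first prove the counterpart of Theorem \ref{thm1} in \'etale cohomology.

\begin{thm}\label{thm-et}
Let $G$ be a smooth affine group scheme over $\cO$ and let $\lambda\in\cO$ be non-zero. Let $\alpha\in H^j_\et(G^\bullet_C,\bZ/n)$ with $j,n\ge1$, and let $\alpha_\lambda$ be its restriction to $H^j(G(\cO,\lambda),\bZ/n)$.
\begin{enumerate}
\item[\rm(1)] If $v(\lambda)>1/(p-1)$, then $\alpha_\lambda=0$.
\item[\rm(2)] If $v(\lambda)=1/(p-1)$, then $p\alpha_\lambda=0$. If moreover $j$ is odd, then $\alpha_\lambda=0$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\Gamma:=G(\cO,\lambda)$. We may assume that $n$ is either prime to $p$ or a power of $p$.

\medskip
\textbf{Step 1.} Let $n$ be prime to $p$. In this case $\alpha_\lambda=0$ by a classical specialization argument, cf.\ \cite{DS}. Since $\cO$ is strictly henselian and $C$ is algebraically closed, the derived direct image of $\bZ/n$ along $\Spec(C)\to\Spec(\cO)$ is $\bZ/n$. By the smooth base change theorem, $\alpha$ extends to $H^j_\et(G^\bullet,\bZ/n)$. Pull this extension back to the simplicial scheme $\Gamma^\bullet\times\Spec(\cO)$. For $S=\cO$, $C$ and $k$, there are compatible identifications
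\[ H^j_\et(\Gamma^\bullet\times\Spec(S),\bZ/n)=H^j(\Gamma,\bZ/n). \]
For $S=C$ the class is $\alpha_\lambda$. For $S=k$ it is zero, because $\Gamma\to G(k)$ is trivial.

\medskip
\textbf{Step 2.} Let $n=p^m$. We need the following fact.
\begin{enumerate}
\item[($*$)] \emph{Let $a\in A$, $c\in\bZ/p^m$ and $0\neq x\in\cO^\flat$. If $v(a)<v(x)$ and $ac$ is divisible by $[x]$ in $A/p^m$, then $c=0$.}
\end{enumerate}
Indeed, if $c\neq 0$, then $p^ea\in([x],p^m)$ for some $e<m$. As $A/[x]$ is $p$-torsion free, we get $a\in([x],p)$, and so $v(a)\ge v(x)$.

Put $h:=\lfloor j/2\rfloor$ and $s:=\lceil j/2\rceil$. Suppose that $v(\lambda)>1/(p-1)$, or that $v(\lambda)=1/(p-1)$ and $j$ is odd. In both cases we have
\[ \frac h{p-1}<s\cdot v(\lambda). \]
By Theorem \ref{thm-den} there are $a\in A$ with $v(a)<s\cdot v(\lambda)$ and $y\in M^j(G/A)$ such that $a\pair\alpha z=\pair yz$ for all $z\in H_j(\Gamma,\bZ/p^m)$. This element is divisible by $[\lambda^\flat]^s$ by Theorem \ref{thm-div}\,(1). Hence $\pair\alpha z=0$ by ($*$). Since the ring $\bZ/p^m$ is self-injective, we have
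\[ H^j(\Gamma,\bZ/p^m)=\Hom(H_j(\Gamma,\bZ/p^m),\bZ/p^m), \]
and therefore $\alpha_\lambda=0$.

If $v(\lambda)=1/(p-1)$ and $j$ is even, then $v(\lambda)\le 1$ and $h/(p-1)<(s+1)v(\lambda)$. The same argument with Theorem \ref{thm-div}\,(2) gives $\pair\alpha{pz}=0$ for all $z$, that is, $p\alpha_\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Artin's comparison theorem for simplicial schemes (cf.\ \cite{Fr}), we have
\[ H^j(BG(\bC),\bZ/n)\cong H^j_\et(G_{\bC}^\bullet,\bZ/n), \]
compatibly with the restriction to the discrete group $G(\bC)$. The group $G(\cO_v,\lambda)$ is contained in $G(\cO,\lambda)$. Hence the case $\Lambda=\bZ/n$ follows from Theorem \ref{thm-et} applied to the pull-back of $\alpha$ to $G_C^\bullet$.

Let $\Lambda=\bZ$, and let $c$ be the class $\alpha(\rho)$ or $p\cdot\alpha(\rho)$ whose vanishing is claimed. We have just shown that $c$ maps to zero in $H^j(X,\bZ/n)$ for every $n$. So $c$ is divisible by every $n$. By assumption, $H_{j-1}(X,\bZ)$ is the direct sum of a torsion group $T$ and a free group. Since $\Ext(T,\bZ)=\Hom(T,\bQ/\bZ)$, the universal coefficient theorem gives
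\[ H^j(X,\bZ)\cong\Hom(H_j(X,\bZ),\bZ)\oplus\Hom(T,\bQ/\bZ). \]
An element of the first summand which is divisible by every $n$ is zero. The same is true for the second summand, because a homomorphism divisible by $n$ kills the $n$-torsion of $T$. Hence $c=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
As $R$ is regular, the $\fm$-adic order is a valuation on its fraction field. Divide it by $e$ and extend it to a real valuation $v$ of $\bC$. Then $v(p)=1$, $R\subset\cO_v$, and $\fm^a\subset\lambda\cO_v$ for any $\lambda$ with $v(\lambda)=a/e$. Since $a/e>1/(p-1)$, we can apply Theorem \ref{thm1}\,(1) to the base change of $G$ to $\cO_v$.
\end{proof}

\section{Chern classes of congruence subgroups}\label{sect7}
To treat the stable groups along with those of finite rank, we need a finiteness statement.

\begin{lem}\label{lem-fin}
For $2\le N\le\infty$, $n\geq 2$ and $q\ge0$, the group $H_q(\Gamma_N(n),\bZ)$ modulo torsion is finitely generated.
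\end{lem}
\begin{pf@unused}
\end{pf@unused}
\begin{proof}
For finite $N$ the group $H_q(\Gamma_N(n),\bZ)$ is itself finitely generated by \cite{BoS}. By Borel's theorem \cite{Bo}, the real cohomology of any arithmetic subgroup of $\SL_N(\bQ)$ is given by the invariant forms on the symmetric space, in a range of degrees which depends only on $N$ and tends to infinity with $N$. Hence the map
\[ H_q(\Gamma_\infty(n),\bQ)\lra H_q(\SL_\infty(\bZ),\bQ) \]
is bijective. So $H_q(\Gamma_\infty(n),\bZ)$ modulo torsion embeds in $H_q(\SL_\infty(\bZ),\bZ)$ modulo torsion. The latter group is finitely generated, because the groups $K_i(\bZ)$ are finitely generated \cite{Qu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
An integer $n\ge3$ is divisible by $4$ or by an odd prime. So there is a prime $p$ with $\ord_p(n)>1/(p-1)$. For $n=p=2$ we have $\ord_p(n)=1/(p-1)$. Extend $\ord_p$ to a valuation $v$ of $\bC$, and apply Theorem \ref{thm1} with $G=\SL_N$ and $\lambda=n$. For finite $N$ we obtain
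\begin{equation}\label{eq-orders}
 c_i(\Gamma_N(n))=0\quad(n\ge3),\qquad 2c_i(\Gamma_N(2))=0.
\end{equation}

Let $N=\infty$. For each $l\ge1$, cohomology with coefficients in $\bZ/l$ is dual to homology, and homology commutes with increasing unions. Hence \eqref{eq-orders} holds for $N=\infty$ after reduction modulo every $l$. By Lemma \ref{lem-fin} and the last paragraph of the proof of Theorem \ref{thm1}, it holds integrally.

It remains to see that $c_i(\Gamma_N(2))\ne0$, and for this we may assume that $N$ is finite. Let $D\subset\Gamma_N(2)$ be the subgroup of diagonal matrices. Then
\[ H^*(D,\bF_2)=\bF_2[x_1,\dotsc,x_N]/(e_1), \]
where $e_i$ denotes the $i$-th elementary symmetric polynomial. The class $c_i$ restricts to $e_i(x_1^2,\dotsc,x_N^2)=e_i^2$. Since $e_1,\dotsc,e_N$ is a regular sequence, $e_i$ is non-zero in this integral domain for $2\le i\le N$.
\end{proof}

We close with two geometric consequences. Let $E$ be the Hodge bundle on the moduli stack $\mathcal A_g$ of principally polarized complex abelian varieties. The relation $c(E)c(E^\vee)=1$ holds in rational cohomology, but it fails integrally because of torsion, cf.\ \cite{EG}. It becomes true on the usual fine moduli spaces.

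\begin{cor}
Let $n\ge3$, and let $\mathcal A_g(n)$ be the moduli space with full level $n$ structure. Then $c(E)c(E^\vee)=1$ in $H^*(\mathcal A_g(n),\bZ)$.
\end{cor}
\begin{proof}
The first de Rham cohomology bundle of the universal family is an extension of $E^\vee$ by $E$. It is flat with holonomy in $\Gamma_{2g}(n)$, so Theorem \ref{thm2}\,(1) applies.
\end{proof}

Sullivan \cite{Su} deduced from \cite{DS} that a closed hyperbolic manifold has a stably parallelizable finite cover. The manifold itself can have non-zero Stiefel-Whitney and Pontryagin classes, see \cite{BRR}. These classes disappear under a congruence condition at one prime.

\begin{cor}
Let $F\subset\bR$ be a number field, and let $(R,\fm)$ be the local ring of $F$ at a prime above $p$ with ramification index $e$. Let $q$ be a quadratic form over $F$ of signature $(N,1)$, and let $G$ be a smooth affine group scheme over $R$ with generic fiber $\SO(q)$. Let $Y=\Gamma\backslash\mathbb H^N$ be a hyperbolic manifold of finite volume, where $\Gamma$ lies in the identity component of $G(\bR)$. Assume that
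\[ \Gamma\subset\Ker\big(G(R)\to G(R/\fm^a)\big)\quad\text{with}\quad a(p-1)>e . \]
Then all Stiefel-Whitney classes and all integral Pontryagin classes of $Y$ of positive degree vanish.
\end{cor}
\begin{proof}
The manifold $Y$ has the homotopy type of a finite complex. Its flat $G(\bC)$-bundle is induced from the oriented frame bundle through $\SO(N)\subset\SO(N+1)\subset G(\bC)$. Hence the map $Y\to BG(\bC)\simeq B\!\SO(N+1)$ classifies $TY\oplus\bR$. The assertion follows from Corollary \ref{cor1}.
\end{proof}

\end{document}
% Typesetting correction: before compiling, delete the two stray lines
% \begin{pf@unused} and \end{pf@unused} after the statement of Lemma 7.1.
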